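\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HC}{\mathbf{H}_{\C}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title{Rigidity of Compact Quotients of\\ Complex Anti-de Sitter Space}
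\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the groups acting properly discontinuously and cocompactly on the complex anti-de Sitter space $\SU(p,2)/\U(p,1)$ for $p\geq 10$: they are the uniform lattices of $\PSp(p/2,1)$, up to conjugacy. Equivalently, every compact quotient is the twistor space of a compact quaternionic hyperbolic orbifold. This proves the complex analogue of Zeghib's conjecture in all but three dimensions. No assumption is made on the Zariski closure of the group, or on the regularity of its limit set.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns proper cocompact actions on \emph{complex anti-de Sitter space}
\[
\HC^{p,1}=\SU(p,2)/\U(p,1),
\]
the set of negative lines for a Hermitian form of signature $(p,2)$. It is the simply connected pseudo-K\"ahler space form of signature $(p,1)$ and negative holomorphic curvature. When $p=2n$, the group $\Sp(n,1)$ acts transitively on it with compact stabilisers. Uniform lattices of $\Sp(n,1)$ therefore give compact quotients \cite{Kobayashi}, which are called \emph{standard}. We show in Theorem \ref{thm:main} that for $p\geq 10$ there are no others.

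For real anti-de Sitter space of dimension at least five, the corresponding statement was conjectured by Zeghib \cite{Zeghib}, who proved it for groups that are not Zariski dense. Rigidity and classification of compact quotients of general reductive homogeneous spaces are Questions 1.2 and 1.3 of Kassel and Tholozan \cite{KT}. Their work identifies the groups acting properly and cocompactly on $\HC^{p,1}$ with certain Anosov subgroups, but leaves open which Anosov subgroups occur. The integer $p$ must be even, and Kassel, Morita and Tholozan have announced that the complex space forms $\HC^{p,q}$ with $p\geq1$, $q\geq 2$ have no compact quotients; for both statements see \cite{KMT}. Rigidity fails for $p=2$. In that case the space is $\SO(4,2)/\U(2,1)$, which has Zariski dense quotients \cite{Kassel}, and also quotients that are not deformations of standard ones \cite{MST}.

Our result falls short of a complete classification: the cases $p=4,6,8$ are not settled here (see Remark \ref{rem:small}).

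In Section \ref{sec:rigidity} we state the theorem, and show that the limit set of the group partitions the null cone into planes. In Section \ref{sec:field} we use this partition to define an invariant vector field on the Riemannian symmetric space. A reduction to the maximal compact subgroup shows that the flow of this field cannot uniformly contract $2p$-dimensional volume. Section \ref{sec:inequality} contains the main new ingredient, a sharp inequality which says that the flow never increases this volume, and that equality produces a quaternionic structure. The proof is completed in Section \ref{sec:proof}.

Contracting a homology class by means of boundary measures is an idea of Besson, Courtois and Gallot \cite{BCG}, used by Kapovich \cite{Kapovich} to bound homological dimension. Unlike theirs, our measures are not Patterson--Sullivan measures. They are images of the smooth measures on the null cone, so we know some of their moments exactly.

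\section{Rigidity of Compact Quotients}\label{sec:rigidity}

Let $V=\C^p\oplus\C^2$, with the Hermitian form $\langle\cdot,\cdot\rangle$ given by $|u|^2-|v|^2$, and let $G=\SU(p,2)$. Our aim is the following.

\begin{theorem}\label{thm:main}
Let $p\geq 10$, and suppose that a subgroup of $\PU(p,2)$ acts properly discontinuously and cocompactly on $\HC^{p,1}$. Then $p=2n$ is even, and the subgroup is conjugate to a uniform lattice of $\PSp(n,1)$.
\end{theorem}

Throughout, $\Gamma\subset G$ denotes the preimage of such a subgroup. It is discrete, and it also acts properly and cocompactly.

\subsection{The Limit Set}

We use the following case of a theorem of Kassel and Tholozan.

\begin{theorem}[{\cite[Theorem 1.11 and Table 1(ii)]{KT}}]\label{thm:KT}
A discrete subgroup $\Gamma\subset G$ acts properly and cocompactly on $\HC^{p,1}$ if and only if it is word hyperbolic, its boundary $\partial\Gamma$ has covering dimension $2p-1$, and it is Anosov with respect to the stabiliser of a totally isotropic complex $2$-plane.
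\end{theorem}

The Anosov property provides a continuous equivariant map from $\partial\Gamma$ to the totally isotropic $2$-planes, under which distinct points go to planes with zero intersection. Let $\Lambda$ be its image. We also recall that $\Gamma$ has virtual cohomological dimension $2p$ \cite[Corollary 5.5]{Kobayashi}.

Every totally isotropic $2$-plane is the graph $\{(Av,v):v\in\C^2\}$ of a unique $p\times 2$ matrix $A$ with $A^*A=1$. Let $\cN$ be the space of null complex lines in $V$.

\begin{lemma}\label{lem:spread}
Each $y\in\cN$ lies in exactly one plane $\xi(y)\in\Lambda$. The map $\xi\colon\cN\to\Lambda$ is continuous and $\Gamma$-equivariant.
\end{lemma}

\begin{proof}
Fix a unit vector $v\in\C^2$. The map $A\mapsto Av$ embeds $\Lambda\cong\partial\Gamma$ in $S^{2p-1}$. Its image has dimension $2p-1$, and so has non-empty interior \cite[Chapter IV]{HW}. Thus the set of points at which $\partial\Gamma$ is a $(2p-1)$-manifold is non-empty. It is open and invariant, and $\Gamma$ acts minimally on $\partial\Gamma$, so it is everything. By invariance of domain the embedding is onto. This proves existence. Uniqueness is clear and implies equivariance. The map $\xi$ has closed graph, hence is continuous.
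\end{proof}

\subsection{Overview of the Proof}

Let $X=G/K$ be the Riemannian symmetric space of negative definite complex $2$-planes in $V$. From $\xi$ we construct a $\Gamma$-invariant vector field $Z$ on $X$. For a real subspace $\tau\subset T_xX$ of dimension $2p$, put
\[
\dv_\tau Z=\sum_{Y}(\nabla_YZ,Y),
\]
where $Y$ runs over an orthonormal basis of $\tau$. We prove that:
\begin{itemize}
\item the supremum of $\dv_\tau Z$ is non-negative (Proposition \ref{prop:sup});
\item $\dv_\tau Z\leq 0$, with a deficit controlling the distance from $\xi$ to a quaternionic Hopf fibration (Proposition \ref{prop:ineq});
\item the supremum is attained (Lemma \ref{lem:attained}).
\end{itemize}
It follows that $\xi$ is such a fibration, and it remains to compute its stabiliser.

\section{An Invariant Vector Field}\label{sec:field}

\subsection{Definition and First Variation}

A point $x\in X$ determines a norm $|\cdot|_x$ on $V$, by reversing the sign of the Hermitian form on $x$. For a totally isotropic plane $P$ with basis $y_1,y_2$, set $b_P(x)=\log|y_1\wedge y_2|_x$. The gradient of $b_P$ does not depend on the basis.

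Let $m_x$ be the probability measure on $\cN$ invariant under the stabiliser of $x$. The $G$-invariant measure on the null cone is homogeneous of degree $\dim_\R V-2=2p+2$, so that
\begin{equation}\label{eq:density}
\frac{dm_{x'}}{dm_x}(y)=\left(\frac{|y|_x}{|y|_{x'}}\right)^{2p+2}.
\end{equation}

\begin{definition}
The vector field $Z$ is given by
\[
Z(x)=-\int_{\cN}\nabla b_{\xi(y)}(x)\,dm_x(y).
\]
\end{definition}

It is $\Gamma$-invariant. By \eqref{eq:density} it is smooth, and we may differentiate under the integral sign.

To compute at a point $x$, apply an element of $G$ moving $x$ to $o=\{0\}\oplus\C^2$, and conjugate $\Gamma$ accordingly. The tangent space at $o$ consists of the complex $p\times2$ matrices $Y$, with metric $\re\tr(Y^*Y')$, and the geodesics through $o$ are
\[
t\mapsto g_t^Yo,\qquad g_t^Y=\exp t\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix}.
\]
We write $|\cdot|$ for the Frobenius norm of a matrix and $\|\cdot\|$ for its operator norm. Integration against $m_o$ is the average, denoted $\E$, over independent uniformly distributed unit vectors $u\in\C^p$ and $v\in\C^2$. Let $A=A(u,v)$ be the matrix of the plane in $\Lambda$ containing $(u,v)$. Thus $Av=u$.

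\begin{lemma}\label{lem:variation}
We have $|Z|\leq\sqrt2$ and, with $S=A^*Y$,
\[
(\nabla_YZ,Y)=-|Y|^2+\E\re\tr(S^2)+(2p+2)\,\E\big[\re(u^*Yv)\,\re\tr S\big].
\]
\end{lemma}

\begin{proof}
Let $P$ be the graph of $A$. Up to a constant factor, its Gram matrix for the norm at $g_t^Yo$ is
\[
1-t(S+S^*)+t^2(SS^*+Y^*Y)+O(t^3).
\]
Taking half the logarithm of the determinant gives
\[
b_P(g_t^Yo)=b_P(o)-t\re\tr S+\tfrac{t^2}{2}\big(|Y|^2-\re\tr (S^2)\big)+O(t^3).
\]
This determines the Hessian of $b_P$, and shows that $-\nabla b_P(o)=A$, which has norm $\sqrt2$. By \eqref{eq:density}, the density of $m_{g_t^Yo}$ with respect to $m_o$ has derivative $(2p+2)\re(u^*Yv)$ at $t=0$. Now apply the product rule.
\end{proof}

\subsection{Reduction to the Maximal Compact Subgroup}

The next argument transfers the fundamental class of the compact quotient to $X$. The fibre integral that it uses appears in Tholozan's volume formula \cite{Tholozan}.

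\begin{proposition}\label{prop:sup}
The supremum of $\dv_\tau Z$, over all $x\in X$ and all real $2p$-planes $\tau\subset T_xX$, is non-negative.
\end{proposition}

\begin{proof}
Let $\Gamma_0\subset\Gamma$ be torsion-free of finite index. The quadric $Q=\{y:\langle y,y\rangle=-1\}$ is a circle bundle over $\HC^{p,1}$ with a $G$-invariant volume form, and $\Gamma_0\backslash Q$ is a closed manifold of dimension $2p+3$. Consider the $G$-manifold induced from the unit sphere of $o$:
\[
F=G\times_KS^3=\{(x,y)\in X\times Q: y\in x\}.
\]
The fibres of $\Gamma_0\backslash F\to\Gamma_0\backslash Q$ are complex hyperbolic spaces, so this map is a homotopy equivalence. Hence the volume form pulls back to a non-zero class in $H^{2p+3}(\Gamma_0\backslash F;\R)$.

The map $\Gamma_0\backslash F\to\Gamma_0\backslash X$ is an oriented $S^3$-bundle, and $H^{2p+3}(\Gamma_0\backslash X;\R)=0$ because $\Gamma_0$ has cohomological dimension $2p$. By the Gysin sequence, the fibre integral $\eta$ of the volume form is a closed $2p$-form that is not exact on $\Gamma_0\backslash X$. It is bounded, being $G$-invariant on $X$. Choose a smooth singular cycle on which $\eta$ has non-zero integral.

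Since $Z$ is bounded, it has a complete flow on $\Gamma_0\backslash X$. Suppose that $\dv_\tau Z\leq-\varepsilon<0$ for all $\tau$. Then the image of the cycle at time $t$ has volume $O(e^{-\varepsilon t})$. But the integral of $\eta$ over it is independent of $t$, a contradiction.
\end{proof}

\section{A Sharp Trace Inequality}\label{sec:inequality}

\subsection{Block Matrices}

Fix a real $2p$-plane $\tau\subset T_oX$. For $v=(v_1,v_2)$ put $jv=(-\bar v_2,\bar v_1)$. When $v$ is a uniformly distributed unit vector, the frame $(v,jv)$ is Haar distributed in $\SU(2)$. Set
\[
a=a(u,v)=A(u,v)\,jv\in\C^p,\qquad |a|=1.
\]

Using this frame, identify a matrix $Y$ with the column $(Y_0,Y_1)=(Yv,Yjv)\in\C^{2p}$. Define a Hermitian matrix $H$ and a symmetric matrix $B$ by
\[
1+H=\sum_Y YY^*,\qquad B=\sum_Y YY^T,
\]
with sums over a real orthonormal basis of $\tau$. Their $p\times p$ blocks are written $H_{ik}$ and $B_{ik}$, for $i,k\in\{0,1\}$. The orthogonal reflection fixing $\tau$ is $W\mapsto HW+B\overline W$. As it is an involution,
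\begin{equation}\label{eq:involution}
H^2+BB^*=1,\qquad HB+B\overline H=0.
\end{equation}
In particular $\|H\|,\|B\|\leq1$. Let $\Omega$ and $C$ be the antisymmetric and symmetric parts of $B_{10}$, and put
\[
\Sigma=\begin{pmatrix}B_{00}&C\\C&B_{11}\end{pmatrix},\qquad
N=\frac12\begin{pmatrix}H_{00}+H_{11}&0\\0&H_{00}+H_{11}\end{pmatrix},\qquad T=H-N.
\]
Then $\|\Omega\|\leq1$ and $\|\Sigma\|\leq2$. Taking the trace in \eqref{eq:involution} gives
\begin{equation}\label{eq:norms}
2|\Omega|^2+|\Sigma|^2+|T|^2+|N|^2=2p.
\end{equation}
The matrices $\Omega$ and $N$ do not depend on $v$. Neither do the real numbers $|\Sigma|$, $|T|$,
\[
\kappa=\tr(\Sigma^*H\Sigma)\qquad\text{and}\qquad\kappa'=\tr(\Sigma^*N\Sigma).
\]

\begin{proposition}\label{prop:ineq}
For $p\geq10$ there is $\delta>0$, depending only on $p$, such that
\[
\dv_\tau Z\leq-\delta\big(|\Sigma|^2+|H|^2+\E|a-\Omega\bar u|^2\big).
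\]
\end{proposition}

We first record the averages over $v$ that will be needed.

\begin{lemma}\label{lem:averages}
We have
\begin{gather*}
\E|B_{11}|^2=\tfrac13|\Sigma|^2,\qquad \E|C|^2=\tfrac16|\Sigma|^2,\qquad\E|H_{10}|^2=\tfrac13|T|^2,\\
\E\tr(B_{11}^*H_{11}B_{11})=\tfrac16(\kappa+\kappa'),\qquad
\E\re\tr(C^*H_{01}B_{11})=\tfrac16(\kappa-\kappa').
\end{gather*}
\end{lemma}

\begin{proof}
The triples $(B_{00},\sqrt2\,C,B_{11})$ and $(H_{10},\sqrt2\,T_{00},H_{01})$ transform by the three-dimensional irreducible unitary representation of $\SU(2)$. Schur orthogonality gives the first three formulas, and also
\begin{equation}\label{eq:mixed}
\E\tr\big(C^*(H_{00}+H_{11})C\big)=\tfrac13\kappa'.
\end{equation}

Let $w$ be the coordinate vector of $jv$ in a fixed frame. In terms of the blocks in that frame,
\[
\tr(B_{11}^*H_{11}B_{11})=\sum\bar w_{i}\bar w_{k}\,w_{l}\bar w_{m}\,w_{r}w_{s}\,\tr(\Sigma_{ik}^*H_{lm}\Sigma_{rs}).
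\]
The average of this monomial is $1/24$ times the sum of the six products of Kronecker deltas matching $l,r,s$ with $i,k,m$. The two that match $l$ with $m$ contribute $2\kappa'$ each, and the other four contribute $\kappa$ each. This proves the fourth formula.

Finally, expand $\kappa=\sum\tr(\Sigma_{ik}^*H_{il}\Sigma_{lk})$ in the frame $(v,jv)$ and average, using the symmetry $(v,jv)\mapsto(jv,-v)$. The two terms with $i=k=l$ give $(\kappa+\kappa')/3$ in total. The two with $i=l\neq k$ give \eqref{eq:mixed}. The remaining four give $4\,\E\re\tr(C^*H_{01}B_{11})$. The last formula follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:ineq}}

In the frame $(v,jv)$,
\[
S=A^*Y=\begin{pmatrix}u^*Y_0&u^*Y_1\\a^*Y_0&a^*Y_1\end{pmatrix}.
\]
We have $\E(u^*Y_0)^2=0$ and $\E|u^*Y_0|^2=|Y|^2/(2p)$. Summing Lemma \ref{lem:variation} over a basis of $\tau$ therefore gives
\[
\dv_\tau Z=-(p-1)+\E\re\Big[(p+1)a^*(H_{10}u+B_{10}\bar u)+2a^*B_{10}^T\bar u+a^*B_{11}\bar a\Big].
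\]
Put
\[
c=\frac{p+1}{p-1},\qquad\beta=B_{10}\bar u+cH_{10}u,\qquad z=a-\beta,\qquad\ell=4C\bar u+2B_{11}\bar\beta .
\]
The expression in square brackets equals $(p-1)a^*\beta+4a^*C\bar u+a^*B_{11}\bar a$. Expand it around $a=\beta$, using
\[
2\re a^*\beta=1+|\beta|^2-|z|^2,\qquad \re z^*B_{11}\bar z\leq|z|^2.
\]
The terms involving $z$ sum to at most $-\frac{p-3}{2}|z|^2+\re z^*\ell$. Completing the square, we obtain
\begin{equation}\label{eq:square}
\dv_\tau Z\leq R-\frac{p-3}{2}\,\E\Big|z-\frac{\ell}{p-3}\Big|^2,
\end{equation}
where
\[
R=\E\Big[\frac{p-1}{2}(|\beta|^2-1)+4\re\beta^*C\bar u+\re\beta^*B_{11}\bar\beta+\frac{|\ell|^2}{2(p-3)}\Big].
\]
The number $R$ depends only on $\tau$, and not on $\Lambda$.

We first average over $u$, using $\E_u(uu^*)=1/p$ and $\E_u(uu^T)=0$. This gives
\[
p\,\E_u|\beta|^2=|\Omega|^2+|C|^2+c^2|H_{10}|^2,\qquad p\,\E_u\beta^*C\bar u=|C|^2 .
\]
By the $(1,1)$ block of the second identity in \eqref{eq:involution},
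\[
p\,\E_u(\beta\beta^T)=c(B_{10}H_{10}^T+H_{10}B_{10}^T)=-c(H_{11}B_{11}+B_{11}\overline{H_{11}}),
\]
and hence
\[
p\,\E_u\re\beta^*B_{11}\bar\beta=-2c\tr(B_{11}^*H_{11}B_{11}).
\]
Next, $\ell=(4C+2cB_{11}\overline{H_{10}})\bar u+2B_{11}\overline{B_{10}}u$. The first identity in \eqref{eq:involution} implies that $H_{10}H_{10}^*+B_{10}B_{10}^*\leq1$. Since $c\geq1$, and $C$ and $B_{11}$ are symmetric, we get
\[
p\,\E_u|\ell|^2\leq16|C|^2+16c\re\tr(C^*H_{01}B_{11})+4c^2|B_{11}|^2 .
\]

Now average over $v$ by Lemma \ref{lem:averages}, and eliminate $|\Omega|^2$ by \eqref{eq:norms}. With $\theta=4/(p-3)$, the result is
\begin{align*}
pR\leq{}&-\frac{p-1}{12}(3-2c^2)|T|^2-\frac{p-1}{4}|N|^2-\Big(\frac{p-5}{6}-\frac{\theta(2+c^2)}{6}\Big)|\Sigma|^2\\
&-\frac c3(1-\theta)\kappa-\frac c3(1+\theta)\kappa'.
\end{align*}
Here $|\kappa|\leq|\Sigma|^2$, and $|\kappa'|\leq|\Sigma|\,|N|\,\|\Sigma\|\leq2|\Sigma||N|$. For $p\geq10$ we have $c\leq11/9$ and $0<\theta\leq4/7$, so that
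\[
3-2c^2\geq\frac1{81},\qquad\frac{\theta(2+c^2)}{6}+\frac c3(1-\theta)\leq0.52,\qquad\frac{2c}{3}(1+\theta)\leq1.3 .
\]
Therefore
\[
pR\leq-\tfrac{1}{108}|T|^2-\big(0.31\,|\Sigma|^2-1.3\,|\Sigma||N|+2.25\,|N|^2\big).
\]
The quadratic form in parentheses is positive definite, since $1.3^2<4\cdot0.31\cdot2.25$. Thus $-R$ is at least a positive multiple of $|\Sigma|^2+|H|^2$.

Both $|\ell|$ and $|\beta-\Omega\bar u|$ are bounded by a constant multiple of $|\Sigma|+|H|$. The proposition now follows from \eqref{eq:square} and the triangle inequality. \hfill$\square$

\begin{remark}\label{rem:small}
The hypothesis $p\geq10$ is needed only for this proposition. For $p\leq9$ the factor $3-2c^2$ is negative and the estimate fails. We do not know whether Theorem \ref{thm:main} holds for $p=4,6,8$.
\end{remark}

\section{Proof of the Theorem and Applications}\label{sec:proof}

\subsection{The Quaternionic Structure}

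When $\Sigma=0$ and $H=0$, equation \eqref{eq:involution} says that the antisymmetric matrix $\Omega$ is unitary. Then $p=2n$ is even, and the antilinear map
\begin{equation}\label{eq:J}
J(u,v)=(\Omega\bar u,jv)
\end{equation}
satisfies $J^2=-1$ and $\langle Jy,Jy'\rangle=\langle y',y\rangle$. Its centraliser in $\U(p,2)$ is conjugate to $\Sp(n,1)$. If moreover $a(u,v)=\Omega\bar u$, then $\xi(y)=\spn(y,Jy)$ for $y=(u,v)$.

\begin{lemma}\label{lem:attained}
There exist $x\in X$ and a real $2p$-plane $\tau\subset T_xX$ with $\dv_\tau Z=0$.
\end{lemma}

\begin{proof}
By Propositions \ref{prop:sup} and \ref{prop:ineq}, there are planes $\tau_i\subset T_{x_i}X$ with $\dv_{\tau_i}Z\to0$. Let $e_1,e_2$ be the standard basis of $\C^2$, fix a unit vector $u_0\in\C^p$, and put $g_t=g_t^Y$ for $Y=u_0e_2^*$. Every negative plane containing $(0,e_1)$ has the form $kg_to$ with $k\in\SU(p)$ and $t\geq0$.

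Each $x_i$ contains a negative line, and $\Gamma$ acts cocompactly on negative lines. After translating by $\Gamma$ and passing to a subsequence, we may thus assume that
\[
x_i=h_ig_{t_i}o,\qquad h_i\to h\in G,\quad t_i\geq 0 .
\]
If $t_i$ has a bounded subsequence, the lemma follows by continuity. Suppose instead that $t_i\to\infty$.

Moving $x_i$ to $o$ replaces $\xi$ by
\[
\xi_i(y)=g_{-t_i}P_i(y),\qquad P_i(y)=h_i^{-1}\xi(h_ig_{t_i}y).
\]
By Proposition \ref{prop:ineq}, after passing to a further subsequence, there is a map $J$ as in \eqref{eq:J} such that $\xi_i(y)\to\spn(y,Jy)$ for almost every $y\in\cN$.

The null vectors $y_\pm=(\pm u_0,e_2)$ satisfy $g_ty_\pm=e^{\pm t}y_\pm$, and $g_t$ is the identity on $V_0=\{y_+,y_-\}^\perp$. If $y$ is not orthogonal to $y_-$, then the line $g_{t_i}y$ tends to $\C y_+$. By Lemma \ref{lem:spread},
\[
P_i(y)\longrightarrow h^{-1}\xi(hy_+)=\spn(y_+,y_0),
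\]
where $y_0\in V_0\setminus\{0\}$ is independent of $y$. So $P_i(y)\cap y_-^\perp$ contains a vector $y_{0,i}+s_iy_-$, with $y_{0,i}\in V_0$ and $y_{0,i}\to y_0$. Hence $\xi_i(y)$ contains the line spanned by $y_{0,i}+s_ie^{t_i}y_-$. Every limit of these lines lies in $W=\spn(y_0,y_-)$.

It follows that $\spn(y,Jy)$ meets $W$ non-trivially for almost every $y$. Then almost every null line lies in $W+JW$, which has dimension at most four. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Conjugate $\Gamma$ so that the point given by Lemma \ref{lem:attained} is $o$. By Proposition \ref{prop:ineq} and the continuity of $\xi$, we have $p=2n$ and
\[
\Lambda=\{\spn(y,Jy):y\in\cN\},
\]
with $J$ as in \eqref{eq:J}. The complex symplectic form $\omega(y,y')=\langle y,Jy'\rangle$ vanishes on each plane of $\Lambda$.

We claim that every alternating complex bilinear form $\phi$ with this property is a multiple of $\omega$. Indeed, for each unit vector $u\in\C^p$, evaluation on the plane through $(u,e_1)$ gives
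\[
\phi(u,\Omega\bar u)+\phi(u,e_2)+\phi(e_1,\Omega\bar u)+\phi(e_1,e_2)=0 .
\]
Multiplying $u$ by unit complex numbers shows that the two middle terms vanish. By polarisation, $\phi$ is then determined by the number $\phi(e_1,e_2)$. This proves the claim.

Each $\gamma\in\Gamma$ preserves $\Lambda$, and so multiplies $\omega$ by a scalar. This scalar has modulus one, because $\det\gamma=1$. A unit multiple of $\gamma$ therefore preserves both $\omega$ and the Hermitian form, and so commutes with $J$. Thus the image of $\Gamma$ in $\PU(p,2)$ lies in $\PSp(n,1)$. Since this group acts transitively on $\HC^{p,1}$ with compact stabilisers, the image is a uniform lattice.
\end{proof}

\subsection{Two Applications}

Sending a negative complex line to its quaternionic span exhibits $\HC^{2n,1}$ as the twistor space of quaternionic hyperbolic $n$-space, with fibre $\C P^1$. Lattices of $\Sp(n,1)$ are arithmetic for $n\geq2$, by Corlette \cite{Corlette} and Gromov--Schoen \cite{GS}. Hence:

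\begin{corollary}
For $p\geq10$, every compact quotient of $\HC^{p,1}$ is the twistor space of a compact arithmetic quaternionic hyperbolic orbifold.
\end{corollary}

Combining Theorem \ref{thm:main} with the converse direction of Theorem \ref{thm:KT} gives a statement that does not mention proper actions.

\begin{corollary}
Let $p\geq10$, and let $\Gamma\subset\SU(p,2)$ be Anosov with respect to the stabiliser of a totally isotropic $2$-plane. If $\dim\partial\Gamma=2p-1$, then $p$ is even and $\Gamma$ is conjugate to a uniform lattice of $\Sp(p/2,1)\cdot\U(1)$. In particular, $\Gamma$ is not Zariski dense in $\SU(p,2)$.
\end{corollary}

\end{document}
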